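\documentclass[a4paper,11pt,leqno]{amsart}
\usepackage{amssymb,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\re}{\mathbb{R}}
\newcommand{\lieg}{\mathfrak{g}}
\newcommand{\lieu}{\mathfrak{u}}
\newcommand{\Mat}{\mathrm{Mat}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\hY}{\widehat{\mathcal{Y}}}
\newcommand{\Sph}{\mathbf{S}}

\begin{document}

\title[Volume-preserving actions with fixed points]{Volume-preserving actions of simple Lie groups with fixed points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
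We disprove the conjecture of D'Ambra and Gromov that a faithful volume-preserving action of a non-compact simple Lie group on a compact manifold is everywhere locally free. Every linear representation of such a group, origin included, embeds in a mixing, analytic, volume-preserving action on a closed manifold.
\end{abstract}

\maketitle

\section{Introduction}

This article is about the {\bf stabilizers} of volume-preserving actions. A {\bf volume} on a manifold is a smooth positive density. An action of a Lie group is {\bf locally free} at a point if the stabilizer of this point is discrete. The points where this fails form a closed invariant set, the {\bf singular set}. Simple Lie groups will be connected, with finite center.

Suppose that a non-compact simple Lie group acts non-trivially on a connected manifold and preserves a finite volume. It is a classical consequence of the Borel density theorem that the singular set has measure zero (see \cite{Zim, DG}). On a compact manifold it was expected to be empty.

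\begin{conjecture}[D'Ambra--Gromov \cite{DG}; see also \S 1.4 of \cite{BFM}]\label{conj}
A smooth, faithful, volume-preserving action of a non-compact simple Lie group on a compact connected manifold is locally free at every point.
\end{conjecture}

We will see that this is false for every linear non-compact simple group, whatever its real rank, and that there can even be global fixed points.

\subsection{Motivations and earlier work}

\subsubsection{Positive results}
Local freeness at every point is known under additional hypotheses of two kinds.

$\bullet$ {\it An invariant geometric structure.} Gromov \cite{Gro} proved it for Lorentz metrics. Actions preserving a connection were treated by Szaro \cite{Sza} and Zeghib \cite{Zeg}, and certain automorphism groups of Cartan geometries by Bader, Frances and Melnick \cite{BFM}. The role of these results in pseudo-Riemannian rigidity is surveyed in \cite{QB}.

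$\bullet$ {\it Minimality.} Stuck \cite{Stu} showed that a minimal action on a compact manifold is locally free or induced from a proper parabolic subgroup. The second case is incompatible with an invariant volume.

\subsubsection{Known surgeries}
Katok and Lewis \cite{KL} produced non-algebraic volume-preserving actions of lattices by blowing up finite orbits. Benveniste \cite{Ben} did the same for connected groups, along closed homogeneous submanifolds; see \cite{Fis} for a survey. These operations create no singular points, because the blown-up locus fibers equivariantly over a manifold on which the action is locally free.

\subsubsection{From lightlike metrics to volumes}
A volume is not a rigid geometric structure. Neither is a lightlike metric, but Bekkara, Frances and Zeghib \cite{BFZ} showed that an argument of Kowalsky \cite{Kow} still applies to such metrics. Denote by the same letter an element $X$ of the Lie algebra $\lieg$ and the vector field it defines, and by $\phi_X^t$ the flow of this field. The argument rests on the identity
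\begin{equation}\label{rescale}
D_p\phi_X^t(Y_p)=e^{\alpha t}\,Y_{\phi_X^t(p)}\qquad\text{whenever } [X,Y]=\alpha Y \text{ in }\lieg.
\end{equation}
If $\alpha t\to-\infty$ while the points do not escape to infinity, the right-hand side tends to $0$. In \cite{BFZ} this yields nilpotent elements in the stabilizers. The Jacobson--Morozov theorem then yields an orbit which is, up to a finite cover, the {\bf lightcone} $Co^2$, the quotient of $PSL(2,\re)$ by a unipotent one-parameter group.

We use this idea to show that any counterexample to Conjecture \ref{conj} contains lightcones. The same identity is also visible in the counterexamples that we build. Along an end of a locally free action, we change coordinates by a diagonal flow on a compact fiber, for a time that tends to infinity. Nothing can escape from the fiber, so (\ref{rescale}) makes some root vectors vanish at the points that we add to the end.

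\subsection{Two examples}

\subsubsection{The plane}
The linear action of $SL(2,\re)$ on $\re^2$ preserves the area. Its orbits are a fixed point and a double cover of $Co^2$. The total area is infinite, and the obvious compactification $\re P^2$ has no invariant volume. The problem is to fit such an orbit structure into a compact manifold that has one.

\subsubsection{The cusp of a Hilbert modular surface}\label{hilbert}
Here is a counterexample to Conjecture \ref{conj} that can be checked by hand. Let $G=PSL(2,\re)$, and let $\Gamma$ be a torsion-free subgroup of finite index in $PSL(2,\mathbb Z[\sqrt2])$, seen as a lattice in $G\times G$. The group $G$ acts by right translations on the $5$-manifold $\Gamma\backslash(G\times\mathbb H^2)$.

Take Iwasawa coordinates $(z_1,\theta)$ on $G$ and the coordinate $z_2$ on $\mathbb H^2$, with $z_j=x_j+iy_j$. The vector fields of the action are combinations of
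$$y_1\partial_{x_1},\qquad y_1\partial_{y_1},\qquad \partial_\theta,$$
whose coefficients are analytic functions of $\theta$ alone. They preserve the volume $(y_1y_2)^{-2}dx_1dy_1dx_2dy_2d\theta$.

Outside a compact set, the manifold is a finite disjoint union of cusps \cite[Ch.~I]{vdG}. After a left translation, each cusp is the quotient of a set $\{y_1y_2>c\}$ by a cocompact lattice $\Gamma_\infty$ in the group of maps
$$(z_1,\theta,z_2)\mapsto(\eta z_1+b_1,\ \theta,\ \eta^{-1}z_2+b_2),\qquad \eta>0,\quad b_1,b_2\in\re.$$
Put $s=(y_1y_2)^{-1}$ and $w=y_1^3y_2^2$. The three fields and the volume become
$$s^2w\,\partial_{x_1},\qquad 3w\,\partial_w-s\,\partial_s,\qquad\partial_\theta,\qquad w^{-1}\,dx_1\,dx_2\,dw\,ds\,d\theta .$$
The group $\Gamma_\infty$ preserves $s$ and $\theta$, and multiplies $w$ by $\eta$. It acts freely, properly and cocompactly on the space of triples $(x_1,x_2,w)$. So we can compactify each cusp by adding the boundary $\{s=0\}$.

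The three fields and the density above are invariant under $s\mapsto -s$, hence extend analytically to the double. We obtain an analytic volume-preserving action of $PSL(2,\re)$ on a closed $5$-manifold, whose orbits in $\{s=0\}$ have dimension $2$.

Using $w$ in place of the natural coordinate $\sqrt{y_1/y_2}$ amounts to moving each compact cross-section of the cusp by the flow of $y_1\partial_{y_1}-y_2\partial_{y_2}$, for a time proportional to $\log(1/s)$. This is the change of coordinates described above.

\subsection{Statement of results}
The last example concerns one group, is not ergodic, and has no fixed point. The main theorem removes these three restrictions.

\begin{theorem}\label{main}
Let $G$ be a closed non-compact subgroup of $SL(d,\re)$. There is an analytic action of $G$ on a closed connected analytic manifold $M$ such that:
\begin{itemize}
\item the action preserves an analytic volume form, and is mixing;
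\item there is a $G$-equivariant analytic embedding $\re^d\to M$.
\end{itemize}
In particular, the action is faithful and has a global fixed point.
\end{theorem}

The image of a non-trivial representation of a non-compact simple Lie group is closed and non-compact. So every such group has a mixing volume-preserving action with a fixed point on a closed manifold, and the action can be taken faithful if the group is linear. This includes $SL(d,\re)$ for all $d\ge2$, and the groups with property (T). Other stabilizers can be prescribed as well.

\begin{cor}\label{stabilizers}
Let $G$ be as in Theorem \ref{main}, and let $Q$ be the intersection of $G$ with a real algebraic subgroup of $SL(d,\re)$. Then $Q$ is the stabilizer of a point in a mixing, analytic, volume-preserving action of $G$ on a closed connected manifold.
\end{cor}

For instance, hyperbolic spaces, de Sitter spaces, lightcones and flag manifolds all occur as orbits. Among these singular orbits, the lightcone is the one that cannot be avoided.

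\begin{theorem}\label{criterion}
Let a non-compact simple Lie group $G$ act smoothly and non-trivially on a closed connected manifold, preserving a volume. The singular set is non-empty if and only if some connected subgroup locally isomorphic to $SL(2,\re)$ has an orbit which is a finite cover of $Co^2$.
\end{theorem}

The volume is needed here, as one sees from the projective action on the circle.

\subsection{The other ingredients}
The manifold of Theorem \ref{main} comes from a compact homogeneous space $H/\Gamma$. We remove an invariant submanifold and insert a different compact set. As in \cite{KL, Ben}, the volume dictates the smooth structure near the new set.

The local model borrows standard devices from algebraic geometry: the deformation to the normal cone, MacPherson's graph construction \cite[Ch.~5 and \S 18.1]{Ful}, and the comparison of two quotients by a multiplicative group, as in the theory of flips \cite{Tha}. Lemma \ref{spheres} is modelled on the moment-angle manifolds of \cite{DJ}.

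\section{Preliminaries}

Except in \S\ref{key.section}, all manifolds, actions and volumes are real analytic. Products of spheres carry their round volume $d\theta$. Modules are finite-dimensional, and carry an auxiliary Euclidean norm which is not assumed invariant.

If $\re_+^*$ or $\re^*$ acts freely and properly on a manifold and preserves a volume, then contraction with the infinitesimal generator defines a {\bf quotient volume} on the orbit space. It is invariant under every volume-preserving group commuting with the action.

\subsection{Linear models in homogeneous spaces}
Fix $n\geq2$ and put $k=n+1$. We embed $SL(n,\re)$ in $SL(k,\re)$ by $g\mapsto\mathrm{diag}(g,1)$. Let $\Mat$ be the space of matrices with $n$ rows and $k$ columns. The group $SL(n,\re)$ acts on it by left multiplication, so $\Mat$ is the sum of $k$ copies of $\re^n$.

\begin{definition}
Let $SL(n,\re)$ act on closed manifolds $M_0$ and $C$, preserving volumes, and let $U$ be an $SL(n,\re)$-module. We say that $M_0$ {\bf contains the linear model} $C\times U$ if, for some $\epsilon>0$, there is an open embedding
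$$C\times\{u\in U:|u|<2\epsilon\}\longrightarrow M_0$$
which intertwines the infinitesimal actions, and which sends the product volume to a constant multiple of the volume of $M_0$. The action on $C\times U$ is the diagonal one.
\end{definition}

\begin{lemma}\label{ambient}
Let $\Sigma'$ be a product of spheres, with the trivial action. There exist:
\begin{itemize}
\item a simple Lie group $H$ containing $SL(k,\re)$ as a closed subgroup, and a cocompact lattice $\Gamma\subset H$;
\item a closed manifold $B$ with a volume-preserving action of $SL(k,\re)$;
\item an $SL(n,\re)$-module $U'$;
\end{itemize}
such that $H/\Gamma$ contains the linear model $(B\times\Sigma')\times(\Mat\oplus U')$.
\end{lemma}

\begin{proof}
Let $p$ be a large integer, and let $H\cong SO_0(k+p,k)$ be the identity component of the orthogonal group of
$$x_1^2+\dots+x_{k+p}^2-\sqrt2\,(y_1^2+\dots+y_k^2).$$
Let $L\cong SO_0(k,k)$ be the subgroup acting on the last $2k$ variables. The matrices of $H$ with entries in $\mathbb Z[\sqrt2]$ form a cocompact lattice $\Gamma$, because the Galois conjugate form is definite (see \cite[Ch.~5]{Mor}). For the same reason $L\cap\Gamma$ is cocompact in $L$. Thus $B=L/(L\cap\Gamma)$ is a closed submanifold of $H/\Gamma$, with an $L$-invariant volume $db$.

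Embed $SL(k,\re)$ in $L$ through $\re^{k,k}=\re^k\oplus(\re^k)^*$. The Lie algebra of $L$ has the $Ad(L)$-invariant complement
$$\lieu=\mathfrak{o}(p)\oplus(\re^{k,k})^p,$$
where $L$ acts trivially on $\mathfrak o(p)$. The map $(b,\xi)\mapsto\exp(\xi)b$ from $B\times\lieu$ to $H/\Gamma$ is $L$-equivariant, and is an open embedding near $B\times\{0\}$. There it pulls the Haar volume back to $j(b,\xi)\,db\,d\xi$, where $j$ is positive and is annihilated by the vector fields of $L$.

We remove $j$ by a radial change of variable. Let $e=\dim\lieu$, and define $h>0$ by
$$h(b,\xi)^e=e\int_0^1j(b,\tau\xi)\,\tau^{e-1}d\tau .$$
The vector fields of $L$ commute with the dilations of $\lieu$, so they annihilate $h$. They are therefore preserved by the map $(b,\xi)\mapsto(b,h(b,\xi)\xi)$. This map is a diffeomorphism near $B\times\{0\}$, and its Jacobian is $h^e+\frac1e\,\xi\cdot\nabla_\xi(h^e)=j$. Hence $H/\Gamma$ contains the linear model $B\times\lieu$.

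Write $\Sigma'=\prod_i\Sph^{d_i-1}$. For $p$ large, the $SL(n,\re)$-module $\lieu$ has a direct summand $\Mat\oplus\bigoplus_i\re^{d_i}$, with the trivial action on each $\re^{d_i}$. Fix a small $\eta>0$. Near the sphere $\{|x|^{d_i}=\eta\}$ of $\re^{d_i}$, take the coordinates $\theta_i=x/|x|$ and $\tau_i=|x|^{d_i}-\eta$. In these coordinates the Lebesgue measure is $d_i^{-1}d\theta_i\,d\tau_i$. This gives the required model. The module $U'$ is the sum of the remaining summand of $\lieu$ and of one trivial line for each $\tau_i$.
\end{proof}

\subsection{Equivariant resolution}
Varieties, algebraic groups and morphisms are defined over $\re$. We need Hironaka's theorem in the following form, which follows from functorial resolution and principalization \cite[Theorems 3.35 and 3.36, Proposition 3.9.1]{Kol}.

\begin{theorem}\label{hironaka}
Let an algebraic group $\mathbf D$ act on a quasi-projective variety $\overline{\cA}$, and let $\cA^\circ$ be a smooth, dense, invariant open subset. There are a smooth variety $\cY$ with an action of $\mathbf D$, and an equivariant projective morphism $\cY\to\overline{\cA}$ which is an isomorphism over $\cA^\circ$, such that $\cY\setminus\cA^\circ$ is a divisor with simple normal crossings.
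\end{theorem}

\subsection{Removing the zeros of a volume}
A volume form usually acquires zeros on a resolution. They can be removed at the cost of adding dimensions.

\begin{lemma}\label{spheres}
Let $\cY$ and $\cA^\circ$ be as in Theorem \ref{hironaka}, with $\mathbf D$ connected as an algebraic group. Let $\omega$ be a nowhere vanishing regular form of top degree on $\cA^\circ$, and assume that $|\omega|$ is locally integrable on $\cY(\re)$. Then there are a product of spheres $\Sigma$, a manifold $\hY$ without boundary with an action of $\mathbf D(\re)$, and a proper equivariant analytic map $\pi:\hY\to\cY(\re)$, such that:
\begin{enumerate}
\item $\pi^{-1}(\cA^\circ(\re))=\cA^\circ(\re)\times\Sigma$, with the trivial action on $\Sigma$;
\item the complement of this open set is a finite union of invariant submanifolds of codimension at least $2$;
\item $|\omega|\,d\theta$ extends to a volume on $\hY$.
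\end{enumerate}
\end{lemma}

\begin{proof}
Let $D_1,\dots,D_r$ be the irreducible components of $\cY\setminus\cA^\circ$ that have real points. They are smooth, and they are invariant because $\mathbf D$ is connected. Let $a_i\in\mathbb Z$ be the order of $\omega$ along $D_i$.

Consider a real point, and number the components so that $D_1,\dots,D_l$ are those through it. There are local coordinates $(s_1,\dots,s_l,z)$ in which $D_i=\{s_i=0\}$. Then $|\omega|$ is the product of $\prod_{i\le l}|s_i|^{a_i}\,ds\,dz$ with a positive analytic function. Local integrability gives $a_i\geq0$.

Let $\cY^c$ be the manifold with corners obtained by cutting $\cY(\re)$ along all the $D_i(\re)$. A point of $\cY^c$ is a point of $\cY(\re)$ together with a local component of $\cA^\circ(\re)$ at that point. Over the above chart, $\cY^c$ is the disjoint union of the $2^l$ closed orthants. The projection $\cY^c\to\cY(\re)$ is proper, and the action lifts to $\cY^c$.

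Choose an analytic metric on the real line bundle defined by $\mathcal O(D_i)$. One exists, since $\mathcal O(D_i)$ is a difference of two very ample bundles. Let $f_i$ be the norm of the canonical section. In our chart, $f_i$ is a positive analytic function if $i>l$, and is $|s_i|$ times such a function if $i\le l$. So $f_i$ is analytic on $\cY^c$, and $(f_1,\dots,f_l,z)$ are local coordinates on each orthant. Define
$$\hY=\Big\{(y,x_1,\dots,x_r)\in\cY^c\times\prod_{i=1}^r\re^{2a_i+2}\ :\ |x_i|^2=f_i(y)\text{ for all }i\Big\},$$
and $\Sigma=\prod_i\Sph^{2a_i+1}$. Write $\theta_i=x_i/|x_i|$ where $x_i\ne0$. Over an orthant, $\hY$ is parametrized by
$$(x_1,\dots,x_l,\ z,\ \theta_{l+1},\dots,\theta_r),$$
where $x_1,\dots,x_l$ range over full neighbourhoods of $0$. Hence $\hY$ is an analytic manifold without boundary. Its projection $\pi$ to $\cY(\re)$ is analytic and proper. The maps $\theta_i$ identify $\pi^{-1}(\cA^\circ(\re))$ with $\cA^\circ(\re)\times\Sigma$. The complement is the union of the submanifolds $\{x_i=0\}$.

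Since $D_i$ is invariant, $c_i(g,y)=f_i(gy)/f_i(y)$ extends to a positive analytic cocycle on $\mathbf D(\re)\times\cY^c$. We let $g$ act by $(y,x_i)\mapsto(gy,\sqrt{c_i(g,y)}\,x_i)$. This action preserves each $\theta_i$, which proves (1) and (2). Finally, (3) follows from
$$f_i^{a_i}\,df_i\,d\theta_i=2\,|x_i|^{2a_i+1}\,d|x_i|\,d\theta_i=2\,dx_i .$$
\end{proof}

\section{A key fact on the zeros of a root vector}\label{key.section}

\subsection{Propagation of zeros}
Let $f$ be a smooth diffeomorphism of a closed manifold, fixing a point $p$. Assume that the spectral radius $\rho$ of $D_pf$ is greater than $1$. By the strong unstable manifold theorem \cite[\S5]{HPS}, there is a disc $W^{uu}(p)$ through $p$, tangent to the sum of the generalized eigenspaces of modulus $\rho$, such that
$$\mathrm{dist}(f^{-j}q,p)=O\big((\rho-\epsilon)^{-j}\big)\qquad(j\to+\infty)$$
for all $q\in W^{uu}(p)$ and all small $\epsilon>0$.

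\begin{proposition}\label{key}
Let a Lie group act smoothly on a closed manifold, and let $X,Y\in\lieg$ satisfy $[X,Y]=2Y$. Suppose that $Y_p=0$, that $p$ is fixed by $f=\phi_X^T$ for some $T>0$, and that $D_pf$ has spectral radius $\rho>1$. Then $Y$ vanishes on $W^{uu}(p)$.
\end{proposition}

\begin{proof}
Let $q\in W^{uu}(p)$ and $q_j=f^{-j}q$. Fix a small $\epsilon>0$, and a Riemannian metric for which $\|D_pf\|<\rho+\epsilon$. Since $q_j\to p$, we have $\|D_{q_j}f^j\|=O((\rho+\epsilon)^j)$. Since $Y$ is Lipschitz and vanishes at $p$, we have $|Y_{q_j}|=O((\rho-\epsilon)^{-j})$. By (\ref{rescale}),
$$|Y_q|=e^{-2Tj}\,|D_{q_j}f^j(Y_{q_j})|=O\Big(e^{-2Tj}\Big(\frac{\rho+\epsilon}{\rho-\epsilon}\Big)^j\Big).$$
For $\epsilon$ small enough, this tends to $0$.
\end{proof}

\subsection{Proof of Theorem \ref{criterion}}
A finite cover of $Co^2$ has non-discrete stabilizers, which gives one implication. Assume now that the singular set is non-empty.

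The elements of $\lieg$ that vanish somewhere form a non-zero $Ad$-invariant cone $\mathcal C$. It is closed because the manifold is compact, and it spans $\lieg$ because $\lieg$ is simple. Take $X_0\neq0$ with $ad(X_0)$ diagonalizable over $\re$, and let $\alpha>0$ be its largest eigenvalue. Some $Y_0\in\mathcal C$ has a non-zero component $Y$ in the corresponding eigenspace. Then
$$Y=\lim_{t\to+\infty}e^{-\alpha t}Ad(\exp tX_0)Y_0$$
is a nilpotent element of $\mathcal C$. As in \cite{BFZ}, we complete it by the Jacobson--Morozov theorem to a triple with $[X,Y]=2Y$, $[X,Z]=-2Z$ and $[Y,Z]=X$. The corresponding connected subgroup $G_1$ is a finite cover of $PSL(2,\re)$, since $G$ has finite center.

We claim that $Y$ vanishes at a point $q$ which is fixed by no $\phi_X^t$ with $t\ne0$. Start from any zero $p$ of $Y$. If it is not such a point, then it is fixed by $f=\phi_X^T$ for some $T>0$. Let us check that $D_pf$ has spectral radius greater than $1$.

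$\bullet$ If $Z_p\ne0$, then by (\ref{rescale}) it is an eigenvector of $D_pf$, with eigenvalue $e^{-2T}$. As the volume is preserved, $|\det D_pf|=1$, and some other eigenvalue has modulus greater than $1$.

$\bullet$ If $Z_p=0$, then $G_1$ fixes $p$. Its isotropy representation is non-trivial. Otherwise a circle subgroup of $G_1$, which preserves a Riemannian metric, would act trivially on the whole manifold, and so would the simple group $G$. In a non-trivial representation of $\mathfrak{sl}(2,\re)$, the element $X$ has a positive eigenvalue.

By Proposition \ref{key}, $Y$ vanishes at any $q\in W^{uu}(p)\setminus\{p\}$. If the $\phi_X^t$-orbit of $q$ were compact, it would contain $p=\lim f^{-j}q$. Then $f$ would fix $q$, which is absurd. The claim follows.

Every subalgebra of $\mathfrak{sl}(2,\re)$ that strictly contains $\re Y$ also contains $X$. So the stabilizer of $q$ in $G_1$ has Lie algebra $\re Y$. It normalizes this line, hence its elements have the form $c\exp(tX)\exp(sY)$, with $c$ in the finite center of $G_1$. If such an element fixes $q$, then so does a power of $\exp(tX)$, and therefore $t=0$. Thus $G_1.q$ is a finite cover of $Co^2$. $\Box$

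\begin{remark}
The proof shows that, inside the zero set of $Y$, every periodic or fixed point of $\phi_X^t$ has a non-trivial unstable manifold. So the lightcones of a counterexample cannot end at an attracting point at infinity, as they do in $\re P^2$. In \S\ref{hilbert} they wind around the compact cross-section of a cusp. In the next section this role is played by the manifold $B$ of Lemma \ref{ambient}.
\end{remark}

\section{Proof of Theorem \ref{main}}

Choose an even integer $n\geq d$, and embed $SL(d,\re)$ in $SL(n,\re)$ as a diagonal block. Mixing passes to closed non-compact subgroups, so it is enough to treat the group $SL(n,\re)$ and the module $\re^n$. Until the end of \S\ref{end} we assume that
$$G=SL(n,\re),\qquad n\text{ is even},\qquad k=n+1 .$$

\subsection{Reduction to a local model}

\begin{definition}
Let $C\times U$ be a linear model. A {\bf filling} of $C\times U$ is a manifold $N$ with a volume-preserving action of $G$, together with:
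\begin{itemize}
\item a compact invariant subset $K$ of measure zero, called the {\bf core};
\item an equivariant diffeomorphism $N\setminus K\cong C\times(U\setminus\{0\})$, which preserves the volume up to a constant factor.
\end{itemize}
We require that the function $\psi$, equal to $|u|$ on $N\setminus K$ and to $0$ on $K$, be continuous and proper.
\end{definition}

\begin{lemma}\label{gluing}
Let $M_0$ be a closed connected manifold with a volume-preserving action of $G$, containing the linear model $C\times U$, with $\dim U\geq2$. Let $(N,K)$ be a filling of $C\times U$. Then there is a closed connected manifold $M\supset K$, with a volume-preserving action of $G$, such that:
\begin{enumerate}
\item $M\setminus K$ is $M_0\setminus C$, with the same action and volume;
\item a neighbourhood of $K$ in $M$ is a neighbourhood of $K$ in $N$, with the same infinitesimal action, and the same volume up to a constant. The action of $G$ on $K$ is unchanged.
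\end{enumerate}
\end{lemma}

\begin{proof}
Glue $M_0\setminus C$ and $\{\psi<2\epsilon\}\subset N$ along their common open subset $C\times\{0<|u|<2\epsilon\}$, and call the result $M$.

The function $\min(\psi,\epsilon)$, extended by $\epsilon$, is continuous on $M$. It separates any two points that do not lie in a common piece, so $M$ is Hausdorff. The manifold $M$ is the union of the compact sets $\{\psi\le\epsilon\}$ and $M_0\setminus\{|u|<\epsilon\}$. It is connected, since $M_0\setminus C$ is connected and dense in it.

The vector fields of $\lieg$ agree on the overlap, and so do the volumes after rescaling. Since $M$ is compact, these fields integrate to an analytic volume-preserving action of the universal cover $\widetilde G$ \cite{Pal}. Their integral curves through points of $K$ stay in $K$, and are the same as in $N$. On the dense invariant set $M\setminus K$ we recover the given action. So the action of $\widetilde G$ factors through $G$.
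\end{proof}

The theorem is thus reduced to finding a filling whose core contains $\re^n$.

\subsection{A filling with fixed points}

\begin{proposition}\label{filling}
There is a product of spheres $\Sigma$, depending only on $n$, with the following property. Let $B$ be a closed manifold with a volume-preserving action of $SL(k,\re)$, and let $U'$ be a $G$-module. Put
$$C=B\times\Sph^n\times\Sigma,\qquad U=\Mat\oplus U',\qquad W=\re^n\oplus U',$$
where $G$ acts on $C$ through the factor $B$. Then $C\times U$ has a filling $(N,K)$ such that:
\begin{enumerate}
\item $N$ has an invariant open subset $N_1\cong\Mat\times W\times\Sigma\times B$, on which the volume is a constant multiple of the product volume, and on which $G$ acts linearly on $\Mat\times W$ and {\bf trivially} on $\Sigma\times B$;
\item $K\cap N_1$ is the set where the matrix has rank less than $n$;
\item $K$ is a finite union of submanifolds of codimension at least $2$.
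\end{enumerate}
\end{proposition}

The proof has five steps. The first three do not involve $B$ or $U'$.

\medskip
\noindent{\bf Step 1}: A variety with two charts and a volume form.

Write $\langle x,y\rangle=\sum x_iy_i$ and $q(x)=\langle x,x\rangle$ for column vectors of length $k$. For $m\in\Mat$, let $\mu(m)$ be the cross product of the rows of $m$, defined by
$$\langle\mu(m),x\rangle=\det\begin{pmatrix}m\\ x^{T}\end{pmatrix}.$$
It vanishes exactly when $m$ has rank less than $n$, and otherwise it spans $\ker m$. Consider the affine algebraic set
$$\cA=\{(m,t,\nu)\in\Mat\times\mathbb A^1\times\mathbb A^k\ :\ m\nu=0,\ \ \mu(m)=t\nu\}.$$
The connected algebraic group $\mathbf D=GL_n\times GL_1$ acts on it by
$$(g,\beta).(m,t,\nu)=(gm,\ \beta^{-1}\det(g)\,t,\ \beta\nu).$$

We use two invariant open subsets.

$\bullet$ On $\cA_1=\{t\ne0\}$ we have $\nu=\mu(m)/t$, and $(m,t)$ are free coordinates.

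$\bullet$ On $\cA_2=\{q(\nu)\neq0\}$, the equation $m\nu=0$ already forces $\mu(m)$ to be a multiple of $\nu$, and $t=\langle\mu(m),\nu\rangle/q(\nu)$. So $\cA_2$ is the vector bundle of rank $n^2$ over $\{q(\nu)\neq0\}$ with fibers $\Mat_\nu=\{m:m\nu=0\}$.

The union $\cA^\circ=\cA_1\cup\cA_2$ is smooth and irreducible. Note that $\cA_2(\re)$ is the set of all real points with $\nu\neq0$.

\begin{lemma}\label{omega}
The form $\omega=t^{-2}\,dm\wedge dt$ on $\cA_1$ extends to a nowhere vanishing regular form on $\cA^\circ$. The element $(g,\beta)$ multiplies it by $\beta\det(g)^n$. On $\cA_2(\re)$,
\begin{equation}\label{density}
|\omega|=|\nu|^{-n}\,d_\nu m\,d\nu ,
\end{equation}
where $d_\nu m$ is the Euclidean measure of $\Mat_\nu$.
\end{lemma}

\begin{proof}
Up to a permutation of the columns, it suffices to work on the part of $\cA_2$ where $\nu_k\neq0$. Write $\nu=(\nu',\nu_k)$ and $m=(P\,|\,c)$, with $P$ a square matrix. Then $(P,\nu)$ are coordinates, and
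$$c=-P\nu'/\nu_k,\qquad t=\det(P)/\nu_k .$$
For fixed $P$, the Jacobian of $\nu\mapsto(c,t)$ is $\pm\det(P)^2\nu_k^{-n-2}=\pm t^2\nu_k^{-n}$. Hence $\omega=\pm\nu_k^{-n}\,dP\wedge d\nu$, which is regular and does not vanish.

For real $\nu$, the projection of $\nu^\perp$ on the first $n$ coordinates has Jacobian $|\nu_k|/|\nu|$. Applying this to the $n$ rows of $m$ gives (\ref{density}). The effect of $(g,\beta)$ is read off on $\cA_1$.
\end{proof}

\noindent{\bf Step 2}: A vector bundle on which $G$ acts in two different ways.

Consider the square matrix
$$\ell=\begin{pmatrix}m\\ \nu^{T}\end{pmatrix},\qquad\det\ell=t\,q(\nu),$$
and its adjugate $\ell^{\#}$. Define a $k$-dimensional subspace of $\mathbb A^k\oplus\mathbb A^k$ by
$$E=\{(tx,\ \ell x)\}_{x\in\mathbb A^k}\ \text{ on }\cA_1,\qquad E=\{(\ell^\#y,\ q(\nu)y)\}_{y\in\mathbb A^k}\ \text{ on }\cA_2 .$$
The substitution $y=\ell x$ shows that the two definitions agree on $\cA_1\cap\cA_2$. We get a morphism $E$ from $\cA^\circ$ to the Grassmannian $Gr(k,2k)$. It is $\mathbf D$-equivariant, if $(g,\beta)$ acts on the first summand by the scalar $\beta^{-1}\det(g)$, and on the second by $\mathrm{diag}(g,\beta)$.

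Over $\cA_1$, the first projection trivializes the bundle $E$, and in this trivialization $G$ acts trivially on the fibers. Over $\cA_2$, the second projection trivializes $E$, and $g\in G$ acts on the fibers by $\mathrm{diag}(g,1)$.

\medskip
\noindent{\bf Step 3}: Completion over the points where $t=0$ and $\nu=0$.

Let $\overline{\cA}$ be the Zariski closure of the graph of $E$ in $\cA\times Gr(k,2k)$. The projection $\overline{\cA}\to\cA$ is projective and equivariant, and is an isomorphism over $\cA^\circ$. Let $\cY\to\overline{\cA}$ be given by Theorem \ref{hironaka}. Then $m$, $t$, $\nu$ and the equivariant bundle $E$ are defined on all of $\cY$, and the map $(m,t,\nu)$ is proper on $\cY(\re)$.

The density $|\omega|$ is locally integrable on $\cY(\re)$. Indeed, $\cA_2(\re)$ has full measure, $m$ and $\nu$ are bounded on compact sets, and the factor $|\nu|^{-n}$ in (\ref{density}) is locally integrable on $\re^{n+1}$. So Lemma \ref{spheres} applies. It provides $\hY$ and the product of spheres $\Sigma$, which depend only on $n$. We pull $E$ back to a real vector bundle of rank $k$ over $\hY$.

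\medskip
\noindent{\bf Step 4}: The manifold $N$.

Since $k$ is odd, $GL(k,\re)=\re^*\times SL(k,\re)$. Let $GL(k,\re)$ act on $B$, with the scalars acting trivially. This action preserves the volume $db$. Let $E(B)\to\hY$ be the bundle with fiber $B$ associated with $E$, and put
$$\cZ=E(B)\times W .$$
The volume of $\hY$, the fiber volume $db$ and the Lebesgue measure $dw$ define a volume on $\cZ$. As $B$ is compact, the map $(m,t,\nu,w)$ is proper on $\cZ$.

The group $G\subset\mathbf D(\re)$ acts on $E(B)$ and on $W$, and it preserves the volume of $\cZ$. By Step 2, the part of $\cZ$ lying over $\cA_i(\re)$ is
$$\cZ_i=\cA_i(\re)\times\Sigma\times B\times W\qquad(i=1,2).$$
On the factor $B$, the group $G$ acts trivially in $\cZ_1$, and by the given action in $\cZ_2$.

Put $\delta=\dim U$, so that $\dim W=\delta-n^2$. Let $\lambda\in\re_+^*$ act on $E(B)$ through $(\lambda\,\mathrm{Id},\lambda^{-\delta})\in\mathbf D(\re)$, and on $W$ by dilation. Thus
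\begin{equation}\label{weights}
\lambda.(m,t,\nu,w)=(\lambda m,\ \lambda^{n+\delta}t,\ \lambda^{-\delta}\nu,\ \lambda w).
\end{equation}
This action commutes with $G$. It multiplies $\omega$ by $\lambda^{n^2-\delta}$ and $dw$ by $\lambda^{\delta-n^2}$, so it preserves the volume of $\cZ$.

Let $\varrho=|m|^2+t^2+|w|^2$ and $\cZ^+=\{\varrho>0\}$. Along each $\re_+^*$-orbit in $\cZ^+$, the function $\varrho$ increases from $0$ to $\infty$, with positive derivative. So the action on $\cZ^+$ is free and proper, with cross-section $\{\varrho=1\}$. Define
$$N=\cZ^+/\re_+^*,\qquad K=\{\nu=0\}\subset N .$$
The group $G$ acts on $N$, preserving $K$ and the quotient volume. The set $K$ is compact, because $(m,t,\nu,w)$ is bounded on $\{\varrho=1,\ \nu=0\}$.

Let $N_1$ be the image of $\{t>0\}\subset\cZ_1$. The $G$-invariant cross-section $\{t=1\}$ identifies it with $\Mat\times W\times\Sigma\times B$, and the quotient volume is $(n+\delta)\,dm\,dw\,d\theta\,db$. On this cross-section $\nu=\mu(m)$. This proves (1) and (2).

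The part of $K$ where $t\neq0$ is defined by $\mathrm{rank}(m)<n$. It is a finite union of submanifolds of codimension at least $2$, since $m$ has $n+1$ columns. The part of $K$ where $t=0$ is the set lying over $\cY(\re)\setminus\cA^\circ(\re)$, to which Lemma \ref{spheres}(2) applies. This proves (3). In particular $K$ has measure zero.

\medskip
\noindent{\bf Step 5}: The pair $(N,K)$ is a filling of $C\times U$.

The points of $\cZ$ with $\nu\ne0$ are those of $\cZ_2$, and there $m=0$ implies $t=0$. By (\ref{weights}), the set $N\setminus K$ is therefore identified with the $G$-invariant cross-section
$$\{\,|\nu|=1,\ (m,w)\ne0\,\}\subset\cZ_2 .$$
By (\ref{density}), the quotient volume on it is $\delta\,d_\nu m\,dw\,d\sigma(\nu)\,d\theta\,db$, where $d\sigma$ is the round volume of $\Sph^n$.

Write $w=(v,u')\in\re^n\oplus U'$, and put
$$u=(m+v\nu^T,\ u')\in\Mat\oplus U'=U .$$
For each unit vector $\nu$, the map $(m,w)\mapsto u$ is a $G$-equivariant linear isometry from $\Mat_\nu\oplus W$ onto $U$. So $(b,\nu,\theta,u)$ is an equivariant diffeomorphism from $N\setminus K$ onto $C\times(U\setminus\{0\})$, and it preserves the volume up to the factor $\delta$.

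The function $\psi$ is induced by the $\re_+^*$-invariant function
$$(|m|^2+|w|^2)^{1/2}\,|\nu|^{1/\delta},$$
so it is continuous. To see that it is proper, take a point with $0<\psi\le R$. Its representative with $|\nu|=1$ satisfies $|t|=|\mu(m)|\le R^n$, hence $\varrho\le R_1:=R^2+R^{2n}$. Let $\lambda$ be the element that moves this representative to $\{\varrho=1\}$. If $\lambda\le1$, then $1\le\lambda^2R_1$. So $\lambda\geq\min(1,R_1^{-1/2})$ in all cases, and the new value $\lambda^{-\delta}$ of $|\nu|$ is bounded in terms of $R$.

Thus $(m,t,\nu,w)$ is bounded on the closed set $\{\varrho=1,\ \psi\le R\}$, which is therefore compact. Proposition \ref{filling} is proved. $\Box$

\begin{remark}
Identity (\ref{rescale}) is visible in the change of chart. The coordinates on $B$ in $\cZ_1$ and $\cZ_2$ are related by $b_2=\ell.b_1$. Follow the path given by $t=1$, $w=0$ and $m=(\mathrm{diag}(1,\dots,1,e^{-s})\,|\,0)$, with $b_1$ and $\theta$ constant. It converges to a point of the core as $s\to+\infty$. Along it $\ell=\exp(sX)$, with $X=\mathrm{diag}(0,\dots,0,-1,-1)$.

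The elementary matrix $Y=E_{1n}$ satisfies $[X,Y]=Y$, and it has no zero on the homogeneous space $B$ of Lemma \ref{ambient}. By (\ref{rescale}), however, the vector $Y_{b_2}$ reads $e^{-s}Y_{b_1}$ in the coordinate $b_1$. It tends to $0$, and $Y$ does vanish at the endpoint of the path.
\end{remark}

\subsection{Conclusion}\label{end}
Let $\Sigma$ be given by Proposition \ref{filling}. Apply Lemma \ref{ambient} with $\Sigma'=\Sph^n\times\Sigma$. We get a space $M_0=H/\Gamma$ containing a linear model $C\times U$, of the form required by the proposition. Let $(N,K)$ be its filling, and let $M$ be the closed connected manifold given by Lemma \ref{gluing}.

$\bullet$ Fix $(\theta,b)\in\Sigma\times B$. The map $v\mapsto(0,(v,0),\theta,b)$ is an equivariant analytic embedding of $\re^n$ in $N_1$. Its image lies in $K$, so it is an equivariant embedding in $M$.

$\bullet$ By the Howe--Moore theorem \cite{HM}, the action of a non-compact simple Lie group on its quotient by a lattice is mixing. Since $G$ is closed in $H$, it is mixing on $H/\Gamma$. The actions on $M$ and on $H/\Gamma$ agree outside the null sets $K$ and $C$, so $G$ is mixing on $M$.

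$\bullet$ By Proposition \ref{filling}(3) and transversality, every loop of $M$ is homotopic to a loop of $M\setminus K$. The latter is an open subset of the parallelizable manifold $H/\Gamma$. So $M$ is orientable, and its volume is given by a volume form, which the connected group $G$ preserves.

This proves Theorem \ref{main}. $\Box$

\section{Proof of Corollary \ref{stabilizers}}

By Chevalley's theorem \cite[Theorem 5.1]{Bor}, every real algebraic subgroup of $SL(d,\re)$ is the stabilizer of a line in a real algebraic representation $V$. Adding standard and trivial summands, we may assume that $V=\re^n$ is faithful and that $n$ is even. Then $G$ is a closed subgroup of $SL(n,\re)$, and $Q$ is the stabilizer in $G$ of a point of $\mathbb P(\re^n)$. It remains to embed $\mathbb P(\re^n)$ in a mixing volume-preserving action of $SL(n,\re)$.

Let $M$ be the manifold of \S\ref{end}, and put $V_1=\Mat\oplus W$ and $e=\dim V_1$. By Proposition \ref{filling}(1) and (2), $M$ contains the linear model $(\Sigma\times B)\times V_1$, with the trivial action on $\Sigma\times B$. We apply the blow-up of Katok and Lewis \cite{KL} to it. Let $\mathcal R$ be the quotient of $(V_1\setminus\{0\})\times\re$ by the free proper action of $\re^*$ given by
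$$z.(\xi,\zeta)=(z\xi,\ z^{-1}|z|^{1-e}\zeta).$$
This action preserves the Lebesgue measure and commutes with $SL(n,\re)$. So $\mathcal R$ has an invariant volume.

The cross-section $\{\zeta=1\}$ identifies the open subset $\{\zeta\ne0\}$ of $\mathcal R$ with $V_1\setminus\{0\}$, carrying the volume $e\,d\xi$. Its complement is $\mathbb P(V_1)$. The norm of $V_1$ extends to the continuous proper function $|\xi||\zeta|^{1/e}$ on $\mathcal R$. Hence $\Sigma\times B\times\mathcal R$ is a filling, with core $\Sigma\times B\times\mathbb P(V_1)$.

Lemma \ref{gluing} gives a volume-preserving action on a closed connected manifold containing $\mathbb P(V_1)$, hence $\mathbb P(\re^n)$. It agrees with the action on $M$ outside null sets, so it is mixing. $\Box$

\subsection*{Open questions}
The manifolds of Theorem \ref{main} have large dimension, and we do not know the least dimension in which a given simple group can have a fixed point or a singular point. For $PSL(2,\re)$, the example of \S\ref{hilbert} has singular points in dimension $5$. Also, the singular orbits prescribed here are all of algebraic origin. Does every smooth action of a simple Lie group on a closed manifold embed in a volume-preserving action on a closed manifold?

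\end{document}
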